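\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbf Q}\newcommand{\ZZ}{\mathbf Z}
\newcommand{\CC}{\mathbf C}\newcommand{\FF}{\mathbf F}
\newcommand{\cO}{\mathcal O}\newcommand{\fm}{\mathfrak m}
\newcommand{\ee}{\mathbf e}\newcommand{\eps}{\varepsilon}
\newcommand{\sx}{\mathsf x}\newcommand{\sy}{\mathsf y}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\ord}{ord}
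\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\len}{length}

\title{A rank zero $p$-converse theorem for modular abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $A/\QQ$ be a modular abelian surface whose conductor is not a square. We prove that if $L(A,1)=0$, then the $p^\infty$-Selmer group of $A$ is infinite, for every odd ordinary prime $p$ at which Frobenius has distinct eigenvalues and the mod $p$ representation is surjective. When $A$ has no extra endomorphisms these primes have density one. The proof uses Eisenstein congruences for Siegel modular forms of half-integral weight and large genus.
\end{abstract}
\maketitle

\part*{Introduction}

\section{Aims of this paper}

The Birch--Swinnerton-Dyer conjecture predicts that an abelian variety $A/\QQ$ has finite $p^\infty$-Selmer group exactly when $L(A,1)\ne0$. The two implications call for different tools. Euler systems bound the Selmer group from above, and congruences between automorphic forms bound it from below.

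For abelian surfaces without extra endomorphisms, the work of Loeffler and Zerbes addresses the upper bound. They proved an explicit reciprocity law for the $\GSp_4$ Euler system \cite{LZ20}, and deduced in \cite{LZ21b} that $L(A,1)\ne0$ implies finiteness of the Selmer group, under a hypothesis on the eigenvariety. This paper proves the opposite implication: a zero of $L(A,s)$ at $s=1$ produces a Selmer class.

The Hodge--Tate weights of $A$ are repeated, so we have to approximate $A$ by forms of regular weight. Each approximation gives an Eisenstein series with a small constant term. This is useful only if the series itself is nonzero modulo $p$, uniformly along the approximation. We prove this by letting the genus of the Eisenstein series be large, and we show that the cost of doing so is exactly accounted for by the Mazur--Wiles theorem.

\section{Main results of the paper}

An abelian surface $A/\QQ$ is \emph{modular} if there is a globally generic cuspidal automorphic representation $\pi$ of $\PGSp_4$ whose local parameters are those of $A$. Thus $L(A,s)=L(\pi,s-\frac12)$.

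\begin{introthm}\label{A}
Let $A/\QQ$ be a modular abelian surface whose conductor $N_A$ is not a perfect square. Let $p$ be an odd prime such that
\begin{enumerate}
\item $A$ has good ordinary reduction at $p$, and the characteristic polynomial of Frobenius at $p$ has distinct roots;
\item the image of $G_\QQ$ acting on $A[p]$ is $\GSp_4(\FF_p)$.
\end{enumerate}
If $L(A,1)=0$, then $\Sel_{p^\infty}(A/\QQ)$ is infinite.
\end{introthm}

There is no hypothesis on the root number, on the eigenvariety, or on the non-vanishing of an auxiliary $L$-function. The condition on $N_A$ holds, for instance, if some prime divides $N_A$ exactly once.

If $\operatorname{End}(A_{\overline\QQ})=\ZZ$, then (1) and (2) hold for a set of primes of density one, by Serre's open image theorem, Chebotarev's theorem and \cite{Saw}. Hence:

\begin{introcor}
Let $A/\QQ$ be a modular abelian surface with $\operatorname{End}(A_{\overline\QQ})=\ZZ$ and non-square conductor. If $L(A,1)=0$, then either $A(\QQ)$ is infinite, or the $p$-part of the Tate--Shafarevich group is infinite for a density one set of $p$. In particular, if $A(\QQ)$ and the Tate--Shafarevich group are finite, then $L(A,1)\ne0$.
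\end{introcor}

Theorem \ref{A} allows $p=3$. It therefore applies to every surface of non-square conductor whose modularity is proved in \cite[Theorem A]{BCGP}.

\subsection*{Relations to other work}

For elliptic curves, the corresponding statement follows under mild hypotheses from the main conjecture proved by Skinner and Urban \cite{SU14}. See \cite{BT, OAI} for recent work removing hypotheses. In higher rank, Selmer classes have been constructed from vanishing central values in \cite{SU06, BC, Wan}. Those results concern representations with distinct Hodge--Tate weights over CM fields, and do not cover abelian surfaces.

The general method is that of Ribet and Wiles \cite{Rib, Wil}, in the form given to it in \cite{BC}. Our treatment of differential operators follows B\"ocherer and Schmidt \cite{BS}. Going up a tower of groups to force non-vanishing is an idea familiar from Rallis' work on theta lifts \cite{Ral}.

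We use three recent bodies of work as black boxes:
\begin{itemize}
\item coherent cohomology of Siegel threefolds in families \cite{BP21, BP23, LZ21a, LZ21b, BCGP}, as stated in Theorem \ref{input};
\item the non-vanishing theorem of Radziwi\l\l{} and Yang \cite{RY};
\item the description of the discrete spectrum of metaplectic groups \cite{GI, Li}.
\end{itemize}
Several of these are preprints. Like \cite{LZ21b} and \cite{BCGP}, we also rely on Arthur's classification, and so on the twisted weighted fundamental lemma. Its status is discussed in the introduction of \cite{Li}.

\section{Strategy}

\begin{enumerate}
\item We approximate $\pi$ by ordinary representations $\pi_j$ of regular weight. If $L(A,1)=0$, then $L(\pi_j,\frac12+t)$ is $p$-adically small compared with one of its twists, for $j$ large and $t$ $p$-adically small.
\item We transfer $\pi_j$ to the metaplectic group $\Mp_4$, where the spin $L$-function is a standard $L$-function. We then prove two results on forms of half-integral weight modulo $p$.
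\item We construct a Klingen Eisenstein series of genus $m$ from $\pi_j$, with small constant terms in genus 2. One of its Fourier coefficients pairs $\pi_j$ with a product of many theta constants. Using the Cartier operator, we make this coefficient a unit, for some $m$ independent of $j$ and $t$.
\item The resulting congruence yields extensions of one particular character by the other constituents of the Eisenstein Galois representation. Extensions by characters are bounded by the Kubota--Leopoldt factors in the constant term. The excess is a Selmer class for $A$.
\end{enumerate}

\section{Notation and conventions}

\begin{itemize}
\item $A$, $\pi$ and $p$ are as in Theorem \ref{A}, and $V=V_p(A)$. We write $V^+$ for the ordinary $G_{\QQ_p}$-stable plane and $V^-=V/V^+$. The unit roots of Frobenius are $\alpha,\beta$. They are not roots of unity.
\item We fix an isomorphism $\CC\cong\overline\QQ_p$. We write $v$ for the valuation, $\cO$ for the valuation ring, $\fm$ for its maximal ideal and $\FF=\cO/\fm$.
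\item $\eps$ is the cyclotomic character, and $\mathrm{Frob}_q$ is an arithmetic Frobenius.
\item The transfer of $\pi$ to $\GL_4$ is cuspidal, since $V$ is irreducible. By \cite[Theorem 1]{RY} there are an even Dirichlet character $\chi_+$ and an odd one $\chi_-$, of conductors prime to $p$, with $L(\pi\times\chi_\pm,\frac12)\ne0$. We fix them.
\item $S$ is the set of primes dividing $2N_A$ or the conductor of $\chi_\pm$. The symbol $L^S$ omits the factors at $S$ and at $\infty$, but keeps the factor at $p$. We write $G$ for the Galois group of the maximal extension of $\QQ$ unramified outside $S\cup\{p,\infty\}$.
\end{itemize}

\part*{Step 1: Approximation in regular weight}

\section{Spin $L$-values near $A$}

\subsection{Coherent cohomology in families}

We index weights by pairs $(r_1,r_2)$ as in \cite{LZ20}, so $\pi$ has weight $(-1,-1)$. The infinitesimal character is given by
\[ h_1=\tfrac12(r_1+r_2+3),\qquad h_2=\tfrac12(r_1-r_2+1). \]
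An ordinary unramified representation has unitary Satake parameters $\xi_1^{\pm1},\xi_2^{\pm1}$ at $p$, with $v(\xi_i)=-h_i$. For such a representation $\pi'$ put
\[ \mathcal E_p(\pi',\chi,t)=\prod_{i=1,2}\bigl(1-\chi(p)^{-1}p^{t-1/2}\xi_i^{-1}\bigr)\bigl(1-\chi(p)p^{-t-1/2}\xi_i^{-1}\bigr). \]

Let $\mathcal U$ be a small affinoid neighbourhood of $(-1,-1)$ in weight space. Consider the module $H^2_{w_1,\mathrm{an}}(\nu_{\mathcal U},\mathrm{cusp})^{-,\mathrm{fs}}$ of \cite[\S3]{LZ21a}, with paramodular tame level $N_A$. Let $\mathcal H$ be the part which is ordinary and has the residual Hecke eigenvalues of $\pi$. Let $\mathcal X\to\mathcal U$ be the reduced spectrum of its Hecke algebra.

\begin{theorem}[Boxer--Pilloni; Boxer--Calegari--Gee--Pilloni; Loeffler--Zerbes]\label{input}\leavevmode
\begin{enumerate}
\item $\mathcal H$ is finite projective over $\cO(\mathcal U)$, and its formation commutes with specialisation. In sufficiently regular integer weights its fibre is the corresponding part of classical coherent $H^2$. In weight $(-1,-1)$ its fibre contains the class $\eta$ of $\pi$, stabilised by $(\alpha,\beta)$. Let $x\in\mathcal X$ be the point so defined.
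\item The Hecke eigenspaces attached to $x$, and to the points of integer weight near $x$, all have the same dimension.
\item Let $\chi\in\{1,\chi_+\}$. Fix tame test data, that is, an element of the group algebra of $\GSp_4(\QQ_S)$ and two Schwartz functions on $\QQ_S^2$. Let $\mathcal V$ be a small disc around $t=0$. Cup product with two families of $p$-depleted holomorphic Eisenstein series, of weights $k_{1},k_2=h_2+\frac12\pm t$, gives an $\cO(\mathcal U)$-linear map
\[ Z_\chi:\mathcal H\to\cO(\mathcal U\times\mathcal V). \]
On a classical eigenclass belonging to $\pi'$, including $\eta$, and at an integer $t\in\mathcal V$ with $|t|<h_2$, its value is Piatetski-Shapiro's integral at $(s_1,s_2)=(k_1/2,\,1-k_2/2)$. This integral represents
\[ L(\pi'\times\chi,\tfrac12+t)\,L(\pi'\times\chi_-,h_2). \]
Its factor at $\infty$ is nonzero and independent of $\chi$. Its factor at $p$ is the product of the two local $L$-factors, of $\mathcal E_p(\pi',\chi,t)$, and of a nonzero number independent of $\chi$.
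\end{enumerate}
\end{theorem}

For (1) see \cite{BP21, BP23, LZ21b}. The pairing in (3) is constructed in \cite{LZ21a}, and is studied in singular weight in \cite{LZ21b}. The local integrals are those of \cite{LPSZ}.

\begin{note}
Part (2) is the multiplicity one theorem of \cite[\S7]{BCGP}, in the form we need. That theorem says that the higher Hida modules, localised at the prime $\mathfrak q$ defined by $V$ and $(\alpha,\beta)$, are free over the localisation $R_{\mathfrak q}$ of the ordinary deformation ring. It requires $V$ to be pure, ordinary, $p$-distinguished and of large image, which our hypotheses ensure. No condition is imposed on deformations at the bad primes. The patched ring is regular at $\mathfrak q$, so $R_{\mathfrak q}$ is a complete intersection, and the duals of these modules over the weight algebra are free as well. Freeness spreads to a neighbourhood of $\mathfrak q$. In integer weights, higher Hida theory and ordinary higher Coleman theory agree \cite{BP23}, and (2) follows.
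\end{note}

\subsection{A ratio of $L$-values}

Call an integer $t$ \emph{admissible} if it is positive and large, divisible by $2(p-1)$, and $p$-adically small. Admissible integers accumulate $p$-adically at $0$.

\begin{proposition}\label{approx}
There are generic cuspidal representations $\pi_j$ of $\PGSp_4$, and a function $\Lambda(t)$ analytic near $0\in\ZZ_p$, with the following properties.
\begin{enumerate}
\item $\pi_j$ has conductor $N_A$ and is ordinary at $p$. Its parameters satisfy $h_1\equiv h_2\equiv\frac12\pmod{2(p-1)}$, and both $h_2$ and $h_1-h_2$ tend to infinity with $j$.
\item The Galois representations $\rho_j$ of the $\pi_j$, normalised to have multiplier $\eps$, converge to $V$ together with their ordinary characters.
\item For each admissible $t$, the ratio
\[ \Lambda_j(t)=\frac{L^S(\pi_j,\frac12+t)}{L^S(\pi_j\times\chi_+,\frac12+t)} \]
tends $p$-adically to $\Lambda(t)$. If $L(A,1)=0$, then $\Lambda(0)=0$.
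\end{enumerate}
\end{proposition}

\begin{proof}
Since $\mathcal H$ is projective, each component of $\mathcal X$ is finite and surjective over $\mathcal U$. We may therefore choose classical points $x_j\to x$ with weights as in (1), and (2) follows. The conductor of $\pi_j$ divides $N_A$. Swan conductors depend only on the residual representation, and the dimension of inertia invariants can only increase in a limit. So the conductor equals $N_A$ for large $j$.

Points of integer weight are Zariski dense near $x$. By Theorem \ref{input}(2), the coherent sheaf defined by $\mathcal H^\vee$ on the reduced space $\mathcal X$ is thus free near $x$. After shrinking $\mathcal X$, the class $\eta$ extends to an eigenclass with coefficients in $\cO(\mathcal X)$. Applying $Z_\chi$ to it gives a function $\mathcal L_\chi\in\cO(\mathcal X\times\mathcal V)$.

We now choose the test data. Piatetski-Shapiro's integral unfolds to an integral of a split Bessel function $B$ against the two Eisenstein sections \cite[\S\S8--9]{LPSZ}. The Bessel character depends on $\chi_-$ and $h_2$, but not on $\chi$. At $\ell\in S$, take Schwartz functions concentrated close to $(0,1)$. Up to a fixed volume, the local integral is then
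\[ \int_{\QQ_\ell^\times}B(\diag(a,a,1,1))\,\chi(a)|a|^{s_1+s_2-2}\,d^\times a . \]
Choose $g_\ell$ at which the Bessel function of the newvector of $\pi_\ell$ is nonzero. Translating by an element of the Siegel unipotent radical multiplies $B(\diag(a,a,1,1))$ by an additive character of $a$. So a fixed linear combination of unipotent translates of $g_\ell$ cuts the integral down to any given small neighbourhood of $a=1$. The local integral then equals a fixed constant times the value at $g_\ell$ of the Bessel function of the newvector. This holds for every representation of conductor $N_A$ and for both $\chi$.

Hence, at $x'=x_j$ or $x'=x$ and in the range of interpolation,
\[ \mathcal L_\chi(x',t)=C(x',t)\,\mathcal E_p(\pi_{x'},\chi,t)\,L^S(\pi_{x'}\times\chi,\tfrac12+t), \]
with $C$ independent of $\chi$. We have $C(x,0)\ne0$ by the choice of $\chi_-$ and $g_\ell$. Since $\pi$ is tempered, the choice of $\chi_+$ gives $\mathcal L_{\chi_+}(x,0)\ne0$. Put $\Lambda(t)=\mathcal L_1(x,t)/\mathcal L_{\chi_+}(x,t)$. For fixed $t$ we have $\mathcal E_p(\pi_j,\chi,t)\to1$, because $h_2\to\infty$. This proves (3).
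\end{proof}

\part*{Step 2: Forms of half-integral weight}

\section{Hecke operators and Galois representations}

\subsection{Definitions}

Let $g\ge2$. A \emph{level} is a multiple $n$ of $8$, divisible by exactly the primes in $S$, such that $2n$ is a square. Let $\Gamma(n)$ denote Igusa's group $\Gamma(n,2n)\subset\Sp_{2g}(\ZZ)$. Write $\ee(M)=\exp(2\pi i\operatorname{tr}M)$ and $\theta(z)=\sum_{u\in\ZZ^g}\ee(u^tzu)$.

For integers $\lambda_1\ge\lambda_2\ge0$, let $V_\lambda$ be the space of polynomials $F$ in a $g\times2$ matrix $\sx$ such that $F(\sx b)=b_{11}^{\lambda_1}b_{22}^{\lambda_2}F(\sx)$ for upper triangular $b$. This is a representation $\varrho_\lambda$ of $\GL_g$ over $\ZZ$. For $k\in\frac12\ZZ$, let $M_{k,\lambda}(n,p^a)$ be the space of holomorphic forms on $\Gamma(n)\cap\Gamma_0(p^a)$ with automorphy factor $(\theta(\gamma z)/\theta(z))^{2k}\varrho_\lambda(cz+d)$. We omit $p^a$ when $a=0$. Put
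\[ \kappa=(k+\lambda_1,k+\lambda_2,k,\dots,k),\qquad h_i=\kappa_i-i . \]

A form $f=\sum_T a_f(T)\ee(Tz)$ is \emph{integral} if all $a_f(T)\in V_\lambda(\cO)$. Integral forms make up a lattice defined over a finite extension of $\ZZ_p$ \cite{Shi}. A \emph{tame translate} of $f$ is a translate by $\Mp_{2g}(\mathbf A_f^p)$. Tame translates of integral forms are integral. In integer weight this is the $q$-expansion principle. The general case follows on multiplying by $\theta$, whose tame translates are integral and nonzero modulo $\fm$.

We call $f$ \emph{$2$-cuspidal} if none of its $\Mp_{2g}(\mathbf A_f)$-translates has a nonzero coefficient with $\operatorname{rank}T\le2$. For forms of level $n$ it suffices to check tame translates.

\subsection{Hecke operators}\label{hecke}

Let $2k\equiv1\pmod4$. We normalise Satake parameters $\xi_1^{\pm1},\dots,\xi_g^{\pm1}$ so that those of $\theta$ at $q$ are $q^{\pm1/2},\dots,q^{\pm(g-1/2)}$. For $q\notin S$, let $\mathcal P_q$ be the monic Hecke polynomial with roots $q^{1/2}\xi_i^{\pm1}$. For $q\ne p$ its coefficients are $\cO$-linear combinations of tame translations.

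At $p$, let $U_i$ be $p^{\kappa_1+\dots+\kappa_i-i(g+1)}$ times the $\Gamma_0(p)$-double coset of the element $\diag(p1_i,1_{g-i})$ of the Siegel Levi. Up to tame translations and roots of unity, $U_i$ replaces $a_f(T)$ by
\begin{equation}\label{Ui}
\sum_\gamma p^{\lambda_1+\dots+\lambda_i}\varrho_\lambda(\gamma^t)^{-1}a_f(\gamma^tT\gamma).
\end{equation}
Here $\lambda_i=0$ for $i>2$, and $\gamma\ZZ^g$ runs over the sublattices with quotient $(\ZZ/p)^i$. So $U_i$ preserves integrality, and its formula does not change when an even integer is added to $k$. Let $e=\lim(U_1\cdots U_g)^{a!}$.

We use the Bernstein presentation of the Iwahori--Hecke algebra \cite{GS}. The algebra generated by the $U_i$ and $U_g^{-1}$ is $\CC[\xi_1^{\pm1},\dots,\xi_g^{\pm1}]^{S_g}$, with $U_i$ equal to $p^{h_1+\dots+h_i}$ times the $i$-th elementary symmetric function. Suppose $h_g>0$. Then all the $U_i$ are units exactly when, in a suitable order, all the $u_i=p^{h_i}\xi_i$ are units. A Satake parameter has at most one such \emph{ordinary} point above it, and there the algebra is \'etale over the spherical Hecke algebra. Thus if $f$ is a spherical eigenform, $ef$ is an eigenform for all the $U_i$.

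Each $U_i$ is an integral polynomial in the $u$'s, congruent to $u_1\cdots u_i$ modulo $p$. These polynomials depend only on $\lambda$. By Hensel's lemma the $u_i$ can be recovered from the $U_i$ in any complete local $\ZZ_p$-algebra in which the $U_i$ are units.

We let $P$ denote a sufficiently divisible power of $p$, depending on the level. In particular $P$ is a square and $\sqrt P\equiv1\pmod{2n}$. Put
\[ Uf=\sum a_f(PT)\ee(Tz),\qquad \varphi f=f(Pz). \]
Then $U$ is a power of $U_g$, and $U\varphi=1$.

\subsection{Galois representations}

\begin{proposition}\label{galois}
Let $g=m\ge3$, $k>2m+3$ and $2k\equiv1\pmod 4$. The spherical Hecke operators outside $S$ act semisimply on the $2$-cuspidal forms in $M_{k,\lambda}(n)$. For each eigenform $f$ among them:
\begin{enumerate}
\item $\mathcal P_q(q^{k-5/2})\ne0$ for all $q\notin S$.
\item There is $r_f:G\to\GL_{2m}(\overline\QQ_p)$ such that $\mathrm{Frob}_q$ has characteristic polynomial $\mathcal P_q$ for $q\notin S\cup\{p\}$.
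\item If $ef\ne0$, then $r_f|_{G_{\QQ_p}}$ has a complete increasing flag with graded characters $\psi_1,\dots,\psi_{2m}$. Here $\psi_{2m+1-i}=\eps\psi_i^{-1}$, and for $i\le m$ the character $\psi_i\eps^{-h_i-1/2}$ is unramified and sends $\mathrm{Frob}_p^{-1}$ to $u_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Filter the space by the Siegel operators at all cusps. The graded pieces embed in sums of spaces of cusp forms of genus $g'$ and weight $(\kappa_1,\dots,\kappa_{g'})$, with $3\le g'\le m$. The Hecke action on each piece is semisimple. Its Satake parameters are those of a cuspidal representation of $\Mp_{2g'}$, together with $(\chi(q)q^{k-i})^{\pm1}$ for $g'<i\le m$, where $\chi$ is a Dirichlet character unramified outside $S$. By unitarity the cuspidal parameters have complex absolute value at most $q^{m}$. Hence different pieces have no eigensystem in common, and $q^{k-3}$ is never a parameter. This gives semisimplicity and (1).

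The cuspidal representation has an Arthur parameter $\bigoplus\phi_i\boxtimes S_{d_i}$ by \cite[Theorem 1.1]{GI}. By the multiplicity formula and the local results of \cite{Li}, this parameter has infinitesimal character $(\pm h_i)$, and it is unramified with the given Satake parameters at every $q\notin S$. So each $\phi_i$ is self-dual, cuspidal, and regular algebraic up to twist. Twists of the Galois representations of \cite{CH}, together with the characters above, give $r_f$. It is crystalline at $p$ with the expected Hodge--Tate weights and Frobenius eigenvalues. If $ef\ne0$, its Newton and Hodge polygons coincide and have distinct slopes, which gives (3).
\end{proof}

\subsection{Transfer of $\pi_j$ to $\Mp_4$}

In genus 2 let $\kappa_j=(h_1+1,h_2+2)$, where $(h_1,h_2)$ belongs to $\pi_j$. We write $M_{\kappa_j}$ for forms of this weight.

\begin{proposition}\label{mu}
There are a level $n_0$ and linear forms $\mu_j$ on $\bigcup_nM_{\kappa_j}(n,p)$ such that:
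\begin{enumerate}
\item On forms of level prime to $p$, $\mu_j$ is the Petersson product with a cusp form having the Satake parameters of $\pi_j$ outside $S$.
\item $\mu_j$ is integral on integral forms, and is an eigenvector for $U_1,U_2$ with unit eigenvalues.
\item $\mu_j(f_j)$ is a unit for some integral cusp form $f_j=ef_j$ of level $(n_0,p)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The parameter $\phi$ of $\pi_j$ is cuspidal on $\GL_4$, so its global component group is $\{\pm1\}$. By \cite[Theorem 1.4]{GI}, a product of members of the local $\Mp_4$-packets is automorphic exactly when a single sign condition holds.

Choose $\ell$ with $\ord_\ell N_A$ odd. Then $\phi_\ell$ is not of the form $\tau\oplus\tau^\vee$, so it contains an irreducible symplectic constituent with odd multiplicity. Thus $-1$ is nontrivial in the local component group, and the sign can be adjusted at $\ell$. We obtain a cuspidal $\sigma_j$ which is unramified outside $S$ and holomorphic of weight $\kappa_j$ at infinity.

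At a prime of $S$, the parameters are tempered and of bounded conductor. So the local components of the $\sigma_j$ occur in inductions of finitely many discrete series of Levi subgroups, up to unramified twist \cite{GS}. They lie in finitely many Bernstein components, and hence have vectors of a common level $n_0$.

On $M_{\kappa_j}(n_0,p)$, project to $\sigma_j$, apply $e$, and then apply a nonzero linear form. The ordinary part is nonzero because $\sigma_{j,p}$ is an irreducible principal series with $v(\xi_i)=-h_i$. Scale the result so that it maps the integral lattice onto $\cO$. Extend it to higher levels by the normalised trace, which is integral since the indices are prime to $p$. This gives (1) and (2).

Take $f$ integral with $\mu_j(f)=1$. The commutator subgroup of $\GSp_4(\FF_p)$ contains $-1$, so there is a prime $q\equiv1\pmod{2n_0p}$ whose Frobenius acts as $-1$ on $A[p]$. The operator $\mathcal P_q(q^{h_2+1/2})$ kills the images of all Siegel operators. Its eigenvalue on $\sigma_j$ is congruent to $2^4$ modulo $\fm$. So $f_j=e\,\mathcal P_q(q^{h_2+1/2})f$ satisfies (3).
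\end{proof}

\section{The ordinary locus}

\subsection{Frobenius and Cartier operators}

Fix $g\ge2$ and a level $n$. Let $X$ be the smooth moduli scheme for $\Gamma(n)$, over the ring of integers $O$ of a sufficiently large finite extension of $\QQ_p$. Let $\varpi$ be a uniformiser of $O$, and $X^*$ the minimal compactification \cite{FC}. Write $\mathcal E$ for the Hodge bundle and $\omega=\det\mathcal E$. The theta constants
\[ \vartheta_a(z)=\sum_{u\in a+n\ZZ^g}\ee(u^tzu/2n),\qquad a\in(\ZZ/n)^g, \]
generate a line bundle $\mathcal L$ with $\mathcal L^2=\omega$, and define an immersion of $X$ into projective space over $O$ \cite{Mum}. Their pairwise products have no common zero on $X^*$, since on the boundary they restrict to products of theta constants of smaller genus. Forms of weight $(k,\lambda)$ are sections of $\mathcal W=V_\lambda(\mathcal E)\otimes\mathcal L^{2k}$.

Fix a scalar form $H\equiv1\pmod p$ of level $n$ which lifts a power of the Hasse invariant and has weight $w_H$ divisible by $2(p-1)$. Its tame translates are also $\equiv1\pmod p$. Let $Y\subset Y^*=\operatorname{Spec}R$ be the ordinary loci of $X_\FF$ and $X^*_\FF$.

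\begin{lemma}\label{padic}
Let $f\in M_{k,\lambda}(n,p^a)$ be integral over $O$. Its reduction is the expansion of a section of $\mathcal W$ over $Y$. If $g\ge3$, then $f$ is congruent modulo $\varpi$ to an integral form in $M_{k+bw_H,\lambda}(n)$, for all large $b$.
\end{lemma}

\begin{proof}
The canonical subgroup and the $q$-expansion principle make $f$ a section of $\mathcal W$ over the formal completion of $X[1/H]$. This gives the first claim. The boundary has codimension $g$. So for $g\ge3$, $H^1(X[1/H],\mathcal W)$ is finite over the affine ring of $X^*[1/H]$ \cite[Expos\'e VIII]{SGA2}, and its $p$-power torsion is bounded. Hence every formal section is a $p$-adic limit of algebraic ones.
\end{proof}

Let $\widetilde Y\to Y$ be a connected component of the Galois \'etale cover which trivialises the multiplicative part of the $p$-torsion and extracts a $2(p-1)$-th root of the Hasse invariant in $\mathcal L$. Both $\mathcal E$ and $\mathcal L$ are trivial on $\widetilde Y$, with Galois action through $\GL_g(\FF_p)\times\mu_{2(p-1)}$. The ring $\widetilde R=\Gamma(\widetilde Y,\cO)$ is finite over $R$ and embeds in the ring of Fourier series. We enlarge $P$ so that everything descends to $\FF_P$.

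On $\widetilde R$, the operator $\varphi$ is the $\FF$-linear $P$-Frobenius. By Kodaira--Spencer, $\widetilde Y$ has a nowhere vanishing top form with expansion $\bigwedge d\log q_{ij}$. Multiplication by this form identifies $U$ with an iterate of the Cartier operator. Hence $U^a$ locally generates $\mathcal Hom(\varphi^a_*\cO,\cO)$. Both operators commute with the Galois action, so they act on $\Gamma(Y,\mathcal W)$, and $U(\varphi(c)f)=cU(f)$.

\begin{lemma}\label{nil}
Let $\mathcal N\subset\Gamma(Y,\mathcal W)$ be a $\varphi$-stable $R$-submodule, and let $s<g$. Let $I\subset R$ be an ideal whose zeros lie in the boundary strata of genus $\le s$. If $f\in\mathcal N$ has no coefficients of rank $\le s$ at any cusp, then $\varphi^af\in I\mathcal N$ for large $a$.
\end{lemma}

\begin{proof}
View $f$ as a vector in $\widetilde R^d$. Let $J\subset\widetilde R$ be the radical ideal of the preimage of those strata. The Galois conjugates of a coordinate of $f$ are linear combinations of its coordinates. Their elementary symmetric functions lie in $R$ and have no coefficients of rank $\le s$ at any cusp, so they vanish on the strata. Hence the coordinates of $f$ lie in $J$, and those of $\varphi^af$ lie in $J^{P^a}$. A power of $J$ is contained in $I\widetilde R$. Now apply the Artin--Rees lemma to $\mathcal N\subset\widetilde R^d$.
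\end{proof}

\subsection{Lifting congruences}

\begin{proposition}\label{lift}
Let $g\ge3$ and let $f\in M_{k,\lambda}(n,p^a)$ be integral over $O$. Suppose all coefficients of rank $\le2$ of all tame translates of $f$ are divisible by $\varpi^\nu$. Then for every sufficiently divisible $b$,
\[ fH^b\equiv\sum_{i<\nu}\varpi^iU^{a_i}f_i\pmod{\varpi^\nu} \]
for some $a_i\ge0$ and some integral $2$-cuspidal $f_i\in M_{k+bw_H,\lambda}(n)$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the $R$-module spanned by reductions of integral forms of level $n$ and weights $(k+bw_H,\lambda)$. By Lemma \ref{padic}, it is $\varphi$-stable and contains the reduction of $f$. Let $I$ be generated by the reductions of integral scalar $2$-cuspidal forms of weights $bw_H$. Since $\omega$ is ample, $I$ cuts out the strata of genus $\le2$.

Suppose $\nu\ge1$. By Lemma \ref{nil}, $\varphi^{a_0}f\equiv f_0\pmod\varpi$ for some integral $2$-cuspidal $f_0$ of level $n$. So $f\equiv U^{a_0}f_0$. For the $b_0$ which equalises the weights, $(fH^{b_0}-U^{a_0}f_0)/\varpi$ satisfies the hypothesis with $\nu-1$. We conclude by induction, taking all exponents of $H$ divisible by $p^\nu$, so that these powers of $H$ are $\equiv1\pmod{\varpi^\nu}$.
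\end{proof}

\subsection{Theta constants and the Cartier operator}

Let $g=2$, and put $\mathcal M=\Gamma(Y,\Sym^{p-2}\mathcal E\otimes\mathcal L^5)$. This is a finite $R$-module of rank $p-1$.

\begin{proposition}\label{span}
Let $\gamma_1,\dots,\gamma_{p-1}\in\mathcal M$ be linearly independent over $R$. There are $a\ge0$ and a positive multiple $r$ of $4(p-1)$ with the following property. Every cuspidal element of $\mathcal M$ fixed by a power of $U$ has the form
\[ U^a\Bigl(\sum_i\gamma_i\Theta_i\Bigr), \]
where the $\Theta_i$ are homogeneous polynomials of degree $r$ in the theta constants.
\end{proposition}

\begin{proof}
\emph{Theta constants.} Let $\mathcal B$ be the graded ring of sections of powers of $\mathcal L^{4(p-1)}$ on $X_\FF$. It is finite over the subring of polynomials in the theta constants, since these have no common zero. The two rings have the same fraction field, by Mumford's immersion. So some homogeneous $c_0\ne0$ multiplies $\mathcal B$ into that subring. Also $R$ is the increasing union of the Fourier expansions of the graded pieces of $\mathcal B$. Choose $0\ne c\in R$ with $c\mathcal M\subset\sum_iRc_0\gamma_i$.

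\emph{The Cartier operator.} The $R$-submodules $U^a(c\mathcal M)$ increase with $a$, because $\varphi(c)\in cR$ once $c$ is defined over $\FF_P$, which we may assume. So they stabilise at a submodule $\mathcal M'$ with $U\mathcal M'=\mathcal M'$.

At a closed point of the smooth variety $\widetilde Y$, the nonzero function $c$ is part of a basis of the free module $\varphi^a_*\cO$ once $a$ is large. As $U^a$ generates the dual, $U^a(c\cO)=\cO$ there. By \'etale descent, $\mathcal M/\mathcal M'$ is supported on the boundary. Let $f\in\mathcal M$ be cuspidal. Lemma \ref{nil}, with $s=1$ and $I=\operatorname{Ann}(\mathcal M/\mathcal M')$, gives $\varphi^bf\in\mathcal M'$ for large $b$. Hence $f=U^b\varphi^bf\in\mathcal M'$.

\emph{Finiteness.} We use Anderson's contraction argument \cite{And}. Choose generators of $R$ over $\FF_P$ and of $\mathcal M$, and filter $\mathcal M$ by degree. The rule $U(\varphi(c')f)=c'U(f)$ gives $\deg Uf\le P^{-1}\deg f+C$ for a constant $C$. So the elements fixed by some power of $U$ lie in a finite-dimensional space.

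The cuspidal ones therefore lie in $U^a(\sum_iR_0c_0\gamma_i)$, for a single $a$ and a finite-dimensional $R_0\subset R$. For $r$ large, $c_0R_0$ consists of polynomials of degree $r$ in the theta constants.
\end{proof}

\part*{Step 3: The Eisenstein congruence}

From now on $t$ is admissible, $k=t+\frac52$ and $w=k+\frac12$. We take $j$ large in terms of $t$, and write $\kappa_j=(k+\lambda_1,k+\lambda_2)$. Then $\lambda_2$ and $d=\lambda_1-\lambda_2$ are positive, and
\[ \lambda_2\equiv0,\qquad d\equiv-1\pmod{p-1}. \]

\section{Pullbacks of Siegel Eisenstein series}

\subsection{Fourier coefficients}

Let $g$ be even, $k$ large compared with $g$, and $\chi\in\{1,\chi_+\}$. Let $I_g(k,\chi)$ be the degenerate principal series of $\Mp_{2g}(\QQ_S)$ attached to $\chi|\det|^{k-(g+1)/2}$, twisted by the Weil character defined by $\theta$. A section is \emph{integral} if its values lie in $\cO$.

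Complete $\Phi\in I_g(k,\chi)$ by the spherical sections outside $S$ and by the section of weight $k$ at infinity. Let $E_g(\Phi)$ be the resulting holomorphic Eisenstein series, multiplied by
\[ c_g(\chi)=u_g\prod_{i=1}^{g/2}\Gamma(2w-2i)\,\pi^{2i-2w}L^S(\chi^2,2w-2i). \]
Here $u_g$ is a $p$-adic unit, independent of $\chi$, fixed by the next lemma.

For $q$ odd, let $F_q(B,Z)\in\ZZ[Z]$ be the Siegel series polynomial of an integral matrix $B$ of odd size $g+1$. It has constant term $1$ and degree $\delta=\ord_q\det B$. By \cite[Theorem 3.2]{Kat},
\begin{equation}\label{fe}
q^{\delta(w-1-g/2)}F_q(B,q^{-w})=\pm F_q(B,q^{w-g-2}),
\end{equation}
as an identity in $q^{-w}$. The sign depends only on the class of $B$ over $\QQ_q$. Adding a hyperbolic plane to $B$ replaces $Z$ by $qZ$.

A Schwartz function $\phi$ on $\Sym_g(\QQ_S)$ determines a section $\Phi_\phi$ supported on the big cell, whose restriction to that cell has Fourier transform $\phi$. It is integral if $\phi$ is.

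\begin{lemma}\label{eis}
The expansion of $E_g(\Phi_\phi)$ is supported on positive definite $T\in\Sym_g(\ZZ[1/S])$, and
\begin{equation}\label{coef}
a(T)=\phi(T)\,(\det T)^{w-1-g/2}\prod_{q\notin S}F_q\bigl(T\perp\langle-1\rangle,\chi(q)q^{-w}\bigr).
\end{equation}
The form $E_g(\Phi)$ is integral for every integral $\Phi$.
\end{lemma}

\begin{proof}
Only the big cell contributes, so each coefficient is a product of local Whittaker integrals. At infinity the integral vanishes unless $T>0$. For $T>0$ it is a unit times $\pi^{gk}\Gamma_g(k)^{-1}(\det T)^{k-(g+1)/2}$. The duplication formula turns $\pi^{-gk}\Gamma_g(k)$ into the archimedean part of $c_g$. At $S$ the integral is $\phi(T)$.

At $q\notin S$ it is a polynomial in $Z=\chi(q)q^{-w}$. For $\chi(q)=1$ it is the local density of representations of $T$ by $\mathbb H^{w-1}\perp\langle1\rangle$, where $\mathbb H$ is the hyperbolic plane. This lattice is the complement of $\langle-1\rangle$ in $\mathbb H^w$. So the density is that of $T\perp\langle-1\rangle$ by $\mathbb H^w$, divided by $1-q^{-w}$. It equals
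\[ \prod_{i=1}^{g/2}(1-q^{2i}Z^2)\cdot F_q(T\perp\langle-1\rangle,Z). \]
This proves \eqref{coef}, and \eqref{fe} at $q=p$ shows that the coefficients are integral. Finally, any integral section is a sum of tame translates of integral sections supported on the big cell.
\end{proof}

The functional equation of the zeta function shows that, for even $m\ge4$, the ratio $c_{m+2}(1)/c_4(1)$ is a unit times
\begin{equation}\label{b}
b_m(t)=\prod_{\substack{0\le i\le m-3\\ i\ \mathrm{even}}}\Bigl(\zeta_p(1+i-2t)\prod_{\ell\in S}(1-\ell^{2t-i})\Bigr).
\end{equation}
Here $\zeta_p(1-s)$ interpolates $(1-p^{s-1})\zeta(1-s)$ on the relevant residue class of $s$ modulo $p-1$. We regard $b_m$ as a nonzero analytic function near $t=0$. The pole of $\zeta_p$ is cancelled because $S$ is not empty.

\subsection{The pullback}

Put $\Delta_\lambda(B)=B_{11}^{d}(\det B)^{\lambda_2}$ for a $2\times2$ matrix $B$. Its pluriharmonic projection for $\mathrm O(2k)$ is a rational polynomial $\Psi(T_1,B,T_2)$ in three $2\times2$ matrices. It equals $\Delta_\lambda(B)$ whenever $T_1=0$ or $T_2=0$.

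Let $F$ be a scalar form of weight $k$ and genus $2+m$, and write $a(T_1,B,T_2)$ for its coefficient at $\left(\begin{smallmatrix}T_1&B\\B^t&T_2\end{smallmatrix}\right)$. By Ibukiyama's theorem \cite{Ibu},
\[ \mathcal DF=\sum a(T_1,B,T_2)\,\Psi(\sx^tT_1\sx,\ \sx^tB\sy,\ \sy^tT_2\sy)\,\ee(T_1z_1)\ee(T_2z_2) \]
is a form of weight $(k,\lambda)$ in each variable, and $\mathcal D$ commutes with $\Mp_4\times\Mp_{2m}$. Define
\[ K(\Phi)=(\mu_j\otimes1)\,\mathcal DE_{m+2}(\Phi). \]
This is a form of genus $m$, weight $(k,\lambda)$ and level prime to $p$.

The group $\Sp_4\times\Sp_{2m}$ has an open orbit on Lagrangians, consisting of those which meet the first symplectic factor trivially. Call $\Phi$ \emph{open} if it is supported on this orbit at every $\ell\in S$.

\begin{proposition}\label{klingen}
Let $m\ge4$ be even, let $\Phi\in I_{m+2}(k,1)$ be integral and open, and put $K=K(\Phi)$.
\begin{enumerate}
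\item $K$ is integral.
\item $K$ is an eigenform outside $S$, with Galois representation
\[ \rho_j\oplus\bigoplus_{i=0}^{m-3}\bigl(\eps^{t-i}\oplus\eps^{1+i-t}\bigr). \]
\item All coefficients of rank $\le2$ of all tame translates of $K$ lie in $b_m(t)\Lambda_j(t)V_\lambda(\cO)$.
\item If $\Phi=\Phi_\phi$, then $eK\equiv K\pmod\fm$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $G_T$ be the coefficient of $\ee(Tz_2)$ in $\mathcal DE_{m+2}(\Phi)$, and write $\mu_j\circ U=u\mu_j$. Then $a_K(T)=u^{-a}\mu_j(U^aG_T)$ for all $a$. Every term of $\Psi-\Delta_\lambda$ involves $T_1$. So for $a$ large, $U^aG_T$ is integral and
\begin{equation}\label{GT}
U^aG_T\equiv\sum_{T_1,B}a(P^aT_1,B,T)\,\Delta_\lambda(\sx^tB\sy)\,\ee(T_1z_1)\pmod p .
\end{equation}
This proves (1). The same argument applies to $m=2$ and $\chi=\chi_+$.

(2) Unfold the Petersson product. Only the open orbit contributes. So $K$ is the Klingen Eisenstein series on the parabolic with Levi $\GL_{m-2}\times\Mp_4$, induced from a power of $|\det|$ and a representation with the Satake parameters of $\sigma_j$ (cf.\ \cite{Gar, Gan}). The power of $|\det|$ contributes the parameters $q^{\pm(k-i)}$ for $3\le i\le m$.

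(3) Translates of $\Phi$ by $\Mp_{2m}(\QQ_S)$ are again integral and open. So it suffices to treat the image of $K$ under the Siegel operator to genus 2. This operator commutes with $\mathcal D$. It sends an Eisenstein series, before normalisation, to the one attached to the restricted section $\Phi'\in I_4(k,1)$. Thus the image of $K$ is a unit times $b_m(t)K(\Phi')$, and $\Phi'$ is integral and open.

For $m=2$ the open orbit is a copy of $\Sp_4$. So for either $\chi$, open sections correspond bijectively to genuine compactly supported smooth functions on $\Mp_4(\QQ_S)$, compatibly with integrality. Let $\Phi''\in I_4(k,\chi_+)$ correspond to the same function as $\Phi'$.

We compare the two doubling integrals \cite{Gan}. Their factors at $S$ are the same convolution operator. Their factors at infinity agree because $\chi_+$ is even. The unramified factors, multiplied by the Dirichlet $L$-values in $c_4(\chi)$, give $L^S(\pi_j\times\chi,k-2)$. Therefore
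\[ K(\Phi')=\Lambda_j(t)K(\Phi''), \]
and $K(\Phi'')$ is integral by the proof of (1).

(4) Choose $P$ so that $\phi$ is unchanged on scaling $T_1$ or $T_2$ by $P$. The matrices with blocks $(P^aT_1,B,PT)$ and $(P^{a+1}T_1,B,T)$ are equivalent over $\ZZ[1/p]$. By \eqref{coef} and \eqref{fe}, their coefficients are congruent modulo $p$. So \eqref{GT} gives $UK\equiv uK\pmod p$, and $\lim U^{a!}K\equiv K\pmod\fm$. Above the Satake parameter of $K$, the operator $U$ is a unit only at the ordinary point. Hence this limit is $eK$.
\end{proof}

\section{Non-vanishing modulo $p$}

\begin{theorem}\label{primitive}
There is an even $m\ge4$ with the following property. For every admissible $t$, large in terms of $m$, and every $j$ large in terms of $t$, there is an integral open section $\Phi_\phi\in I_{m+2}(k,1)$ with $K(\Phi_\phi)\not\equiv0\pmod\fm$.
\end{theorem}

The essential point is that $m$ depends on neither $t$ nor $j$.

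\begin{proof}
\emph{Reduction to a fixed module.} In genus 2 the coefficient space $V_\lambda$ is $\det^{\lambda_2}\otimes\Sym^d$. Let $\ev$ send a binary form of degree $d$ over $\cO$ to the $\FF$-valued function it defines on $\FF_p^2$. This map is $\GL_2(\FF_p)$-equivariant. It sends the $d$-th power of an $\FF_p$-linear form to its $(p-2)$-th power. These powers span a copy of $\Sym^{p-2}\FF^2$. If the coefficients of $\ev(f)$ lie in this span, then $\ev(f)\in\mathcal M$, as one sees on the cover $\widetilde Y$.

Let $U'$ be the normalised Hecke operator of $\diag(P,1)$ in the Levi. It is invertible on ordinary integral forms, and it acts on $\mu_j$ by a unit. As in \eqref{Ui}, it replaces the binary form $a_f(T)$ by
\[ \sum_\gamma a_f(\gamma^tT\gamma)\circ(P\gamma^{-1}), \]
where each $P\gamma^{-1}$ has rank one modulo $p$. Modulo $\fm$, each summand is the $d$-th power of an $\FF_p$-linear form times a value of $\ev(f)$. We draw two conclusions.
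\begin{itemize}
\item[(i)] For integral $f$, the class of $\mu_j(f)$ modulo $\fm$ depends only on $\ev(f)$.
\item[(ii)] For $f_j$ as in Proposition \ref{mu}, $\ev(f_j)$ is a cuspidal element of $\mathcal M$ fixed by a power of $U$.
\end{itemize}

\emph{Three auxiliary forms.} Choose $\sy_0\in M_{4\times2}(\ZZ_p)$ of rank 2 modulo $p$ with $\sy_0^t\sy_0=0$. Choose $B^{(1)},\dots,B^{(p-1)}\in M_{2\times4}(\ZZ)$ such that the matrices $B^{(i)}\sy_0$ are invertible modulo $p$ and their first columns span distinct lines. For a large power $n_1$ of 2, put
\[ \theta^{(i)}=\sum_{B\equiv B^{(i)}\ (n_1)}\Delta_\lambda(\sx^tB\sy_0)\,\ee(BB^tz). \]
The polynomial is pluriharmonic in $B$, so $\theta^{(i)}$ is a form of weight $(2,\lambda)$. Its level and $\ev(\theta^{(i)})$ are independent of $j$ and $t$. Its term of smallest trace comes from $B^{(i)}$ alone. These leading coefficients form a basis of $\Sym^{p-2}\FF^2$, so the determinant of the $\ev(\theta^{(i)})$ is a nonzero series.

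Next let $\phi_1$ be the function on $M_{2\times4}(\QQ_S)$ which is supported on integral matrices and is given there by $\prod_{\ell\in S}\ee((B_{11}+B_{22})/\ell)$. Put $\theta_1=\sum\phi_1(B)\ee(BB^tz)$. This form has weight 2 and constant term 1.

Finally let $\mathbf 1$ denote the characteristic function of half-integral matrices over $\ZZ_S$. Let $E'=E_2(\Phi_{\mathbf 1})$, with trivial character and large weight $k'\equiv-\frac32\pmod{2(p-1)}$. By \eqref{coef} and \eqref{fe}, its level and its reduction are independent of $k'$. Its coefficient at the identity matrix is 1.

\emph{Choice of $m$.} Choose a level $n$ which serves for these forms and for the $f_j$. Apply Proposition \ref{span} to $\gamma_i=\ev(\theta^{(i)}\theta_1E')$. It gives $a$ and $r$, independent of $j$ and $t$. Put
\[ m=8+r,\qquad k'=k-m/2 . \]
By (ii), there are integral polynomials $\Theta_i$ of degree $r$ in the theta constants such that
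\[ \ev(f_j)=\ev(U^aF),\qquad F=\sum_i\theta^{(i)}\,\theta_1\,\Theta_i\,E' . \]
The form $F$ has weight $\kappa_j$. By (i), $\mu_j(F)$ is a unit.

\emph{Choice of $\phi$.} Since $2n$ is a square, $\Theta_i=\sum\phi_2^{(i)}(B)\ee(BB^tz)$ for an integral Schwartz function $\phi_2^{(i)}$ on $M_{2\times r}(\QQ_S)$. Let $\phi_0^{(i)}$ be the characteristic function of $B^{(i)}+n_1M_{2\times4}(\ZZ_S)$. Split $B=(B_0|B_1|B_2)$ into blocks with $4$, $4$ and $r$ columns, and define
\[ \phi(T_1,B,T_2)=\mathbf 1(T_1-BB^t)\,\mathbf 1(T_2)\sum_i\phi_0^{(i)}(B_0)\,\phi_1(B_1)\,\phi_2^{(i)}(B_2). \]
Under integral translations of $B_1$, this function transforms by the character $\phi_1$. So on the support of its inverse Fourier transform, twice the corresponding $2\times4$ block is $\pm\ell^{-1}(1_2|0)$ modulo $\ZZ_\ell$, at each $\ell\in S$. This block has rank 2. A point of the big cell lies in the open orbit exactly when its off-diagonal block has rank 2. Hence $\Phi_\phi$ is open.

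Now compute the coefficient of $\mathcal DE_{m+2}(\Phi_\phi)$ at $T_2=1_m$, evaluated at the matrix $\sy$ obtained by extending $\sy_0$ by zeros. Here $\sy^tT_2\sy=0$, so $\Psi$ becomes $\Delta_\lambda(\sx^tB_0\sy_0)$. For $q\notin S$, the matrix with blocks $(T_1,B,1_m)$ is equivalent over $\ZZ_q$ to $(T_1-BB^t)\perp\mathbb H^{m/2}$, because $4\mid m$. By \eqref{coef}, $a(T_1,B,1_m)$ is therefore the coefficient of $E'$ at $T_1-BB^t$, times the sum over $i$ in the definition of $\phi$. Summing over $T_1$ and $B$ gives exactly $F$. So $a_K(1_m)(\sy)=\mu_j(F)$, which is a unit.
\end{proof}

\part*{Step 4: Construction of the Selmer class}

\section{The Eisenstein ideal}

Fix $m$ as in Theorem \ref{primitive}, and a finite extension $L/\QQ_p$ containing $\alpha$ and $\beta$. Consider
\[ r_t=V\oplus\bigoplus_{i=0}^{m-3}\bigl(\eps^{t-i}\oplus\eps^{1+i-t}\bigr), \]
where $\eps^t=\exp(t\log\eps)$. Attach to it the following characters of $G_{\QQ_p}$: the two characters $\psi_1,\psi_2$ of $V^+$, ordered as at $x$, and $\psi_{3+i}=\eps^{t-i}$ for $0\le i\le m-3$.

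Let $\mathcal R$ be the universal deformation ring over $\cO_L$ of the residual determinant of $r_0$ on $G$, together with the $m$ residual characters. It is Noetherian \cite[Proposition 3.7]{Che}. The family $r_t$ defines a homomorphism $y$ from $\mathcal R$ to analytic functions of $t$. Replacing $V$ by $\rho_j$ defines points $y_{j,t}:\mathcal R\to\cO$, which converge to the value of $y$ at $t$.

Consider all ordinary $2$-cuspidal eigenforms as in Proposition \ref{galois}, of any weight and level, with these residual data. Each gives a point of $\mathcal R$. Let $\mathfrak a$ be the intersection of their kernels.

\begin{proposition}\label{ideal}
For every $a\in\mathfrak a$ we have $\ord_{t=0}y(a)\ge\ord_{t=0}b_m+\ord_{t=0}\Lambda$.
\end{proposition}

\begin{proof}
Fix $t$ and $j$, and take $K$ as in Theorem \ref{primitive}. Work over a ring $O$ large enough that $b_m(t)\Lambda_j(t)$ has the valuation of $\varpi^\nu$ for an integer $\nu$. We claim that $\varpi^\nu$ divides $y_{j,t}(a)$, and we may assume $\nu>0$.

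By Propositions \ref{klingen}(3) and \ref{lift}, $K\equiv KH^b\equiv K'\pmod{\varpi^\nu}$. Here $p^\nu\mid b$, and $K'$ lies in the space generated under the $U_i$ by the $2$-cuspidal forms in $M_{k+bw_H,\lambda}(n)$. Let $\mathbb T$ be the $O$-algebra generated, on the ordinary part of this space, by the $U_i$ and the coefficients of the $\mathcal P_q$ for $q\ne p$. It is reduced, by Proposition \ref{galois} and \S\ref{hecke}.

These operators respect the congruence between the two weights. The eigenform $eK$ is nonzero modulo $\varpi$ by Proposition \ref{klingen}(4), and it is congruent to $eK'$. So its eigenvalues define a homomorphism $\mathbb T\to O/\varpi^\nu$, which factors through a local factor $\mathbb T'$.

The map from $\mathcal R$ to the product over the eigensystems of $\mathbb T'$ kills $\mathfrak a$. It lands in $\mathbb T'$, by Chebotarev's theorem and because the $u_i$ can be recovered from the $U_i$. Its composite with $\mathbb T'\to O/\varpi^\nu$ is $y_{j,t}$ modulo $\varpi^\nu$, by Proposition \ref{klingen}(2) and since $p^\nu\mid b$. This proves the claim.

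Letting $j\to\infty$ gives $v(y(a)(t))\ge v(b_m(t)\Lambda(t))$ for all admissible $t$. Now let $t$ tend to $0$ $p$-adically.
\end{proof}

\section{Galois cohomology}

For $\nu\ge1$ put $\mathcal A=L[[t]]/t^\nu$. Let $W_0=\mathcal A(\eps^t)$, and let $W_i$, for $i\ne0$, be the other summands of $r_t$ over $\mathcal A$. Put $W_i^-=V^-\otimes\mathcal A$ if $W_i=V\otimes\mathcal A$, and $W_i^-=W_i$ otherwise. Define
\[ \Sel_i=\ker\Bigl(H^1(G,W_i\otimes W_0^{-1})\to H^1(\QQ_p,W_i^-\otimes W_0^{-1})\Bigr). \]

\subsection{A lower bound}

\begin{proposition}\label{lower}
If $y(\mathfrak a)\subset(t^\nu)$, then $\sum_{i\ne0}\len\Sel_i\ge\nu$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the completed local ring of $\mathcal R/\mathfrak a$ at the characteristic zero point $t=0$. It is reduced, by excellence. The map $y$ induces a surjection $\mathcal T\to\mathcal A$, with kernel $J$ say.

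The constituents of $r_0$ are absolutely irreducible and pairwise distinct. So by \cite[Theorem 1.4.4]{BC}, the quotient $\mathcal S$ of $\mathcal T[G]$ by the kernel of the trace is a generalised matrix algebra. Its entries are finite $\mathcal T$-submodules $C_{ii'}$ of the total fraction ring, with $C_{ii}=\mathcal T$. By \cite[Proposition 1.5.1]{BC}, $C_{ii'}C_{i'i}\subset J$ for $i\ne i'$, and the diagonal blocks modulo $J$ are the $W_i$. The map $G\to\mathcal S$ is continuous modulo each power of the maximal ideal. Indeed, finitely many traces embed $\mathcal S$ in a free $\mathcal T$-module, and the Artin--Rees lemma applies.

\emph{A relation at $p$.} At $t=0$ the character $\psi_3$ is trivial, while the other $2m-1$ local characters have infinite order. Choose $\sigma\in G_{\QQ_p}$ on which all of these are nontrivial. The idempotent $e_0$ of the block $W_0$ may be taken to be a unit multiple of $\prod_{i\ne3}(\sigma-\psi_i(\sigma))$. For all $g_1,g_2,g\in G_{\QQ_p}$,
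\begin{equation}\label{rel}
(g_1-\psi_1(g_1))\,(g_2-\psi_2(g_2))\,(g-\psi_3(g))\,e_0=0\quad\text{in }\mathcal S .
\end{equation}
Indeed, in every $r_f$ the product $\prod_{i\ne3}(\sigma-\psi_i(\sigma))$ maps into the third step of the flag, and the three other factors kill that step.

\emph{Selmer classes.} For $i\ne0$ put
\[ B_i=C_{i0}\Big/\Bigl(JC_{i0}+\sum_{i'\ne0,i}C_{ii'}C_{i'0}\Bigr). \]
By \cite[Theorem 1.5.5]{BC}, $\Hom(B_i,\mathcal A)$ embeds in the group of extensions of $W_0$ by $W_i$ as $\mathcal S/J\mathcal S$-modules. In such an extension, let $v_0=e_0v_0$ lift a basis of $W_0$. At $t=0$, neither $\psi_1$ nor $\psi_2$ is a constituent of $W_i^-$. So we can choose $g_1,g_2$ such that the first two factors of \eqref{rel} are invertible on $W_i^-$. Then $(g-\psi_3(g))v_0$ maps to zero in $W_i^-$ for all $g\in G_{\QQ_p}$, and the class lies in $\Sel_i$. Hence $\len B_i\le\len\Sel_i$.

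\emph{Faithfulness.} We claim that the $C_{i0}$, for $i\ne0$, do not all vanish at a minimal prime $\mathfrak p$ of $\mathcal T$. If they did, the $(0,0)$ entry would be a character $\psi:G\to(\mathcal T/\mathfrak p)^\times$. By \eqref{rel}, it restricts to $\psi_3$ on $G_{\QQ_p}$. It is trivial at $t=0$ and the residue characteristic is zero, so it factors through the cyclotomic $\ZZ_p$-extension.

Fix $q\notin S\cup\{p\}$, and an element $\sigma_q$ of inertia at $p$ with $\eps(\sigma_q)=q$. Then $\psi(\mathrm{Frob}_q)=\psi_3(\sigma_q)$, so $\mathcal P_q(\psi_3(\sigma_q))\in\mathfrak p$. But by Proposition \ref{galois}(1), this element is nonzero at every eigenform used to define $\mathfrak a$. It is therefore a nonzerodivisor in $\mathcal R/\mathfrak a$, and by flatness in $\mathcal T$. This is a contradiction.

\emph{A determinant.} Choose generators $c_{ia}$ of each $C_{i0}$ adapted to a decomposition $B_i=\bigoplus_a\mathcal A/t^{\nu_{ia}}$, allowing $\nu_{ia}=0$. The relations in the $B_i$ give a square matrix $M$ which kills the column vector $(c_{ia})$. Its $(i,i')$ block has entries in $C_{ii'}$, and its diagonal blocks are congruent to $\diag(t^{\nu_{ia}})$ modulo $J$.

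Expand $\det M$ by cycles. Every cycle gives an element of $\mathcal T$, and a cycle meeting two different blocks gives an element of $J$. So $\det M\in\mathcal T$ maps to $t^{\sum\nu_{ia}}$ in $\mathcal A$. By faithfulness, $\det M=0$. Hence $\sum_i\len B_i=\sum\nu_{ia}\ge\nu$.
\end{proof}

\subsection{An upper bound}

\begin{proposition}\label{upper}
If $\Sel_{p^\infty}(A/\QQ)$ is finite, then $\sum_{i\ne0}\len\Sel_i\le\ord_{t=0}b_m$ for every $\nu$.
\end{proposition}

\begin{proof}
At $t=0$, none of the $W_i^-\otimes W_0^{-1}$ has $G_{\QQ_p}$-invariants. So by d\'evissage, if $\Sel_i$ vanishes for $\nu=1$, it vanishes for all $\nu$. We take the summands in turn.

For $V$ and $\nu=1$ the group is $H^1_f(\QQ,V)$, which is zero by assumption.

For $\eps^{t-i}$ with $i\ge1$, and $\nu=1$, the coefficients are $L(-i)$. The classes are locally trivial everywhere, since $H^1(\QQ_\ell,L(-i))=0$ for $\ell\ne p$. By Poitou--Tate duality, the group is dual to a subspace of $H^2(G,L(1+i))$. This is zero by Soul\'e's theorem \cite{Sou}.

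For $\eps^{1+i-t}$ with $i$ odd, Soul\'e's theorem and the Euler characteristic formula give $H^1(G,L(1+i))=0$.

There remains $\eps^{1+i-t}$ with $i$ even, where the coefficients are $\mathcal A(\eps^{1+i-2t})$. Let $X_S$ be the Galois group of the maximal abelian pro-$p$ extension of $\QQ(\mu_{p^\infty})$ unramified outside $S$; recall that $p\notin S$. Restriction embeds $\Sel_i$ in the equivariant homomorphisms from $X_S$ to the coefficients. So $\len\Sel_i$ is at most the length of $X_S$ at the odd character $\eps^{1+i}$.

By Mazur--Wiles \cite{MW}, the unramified quotient of $X_S$ has length $\ord_{t=0}\zeta_p(1+i-2t)$ there if $i>0$, and length $0$ if $i=0$. By class field theory, the subgroup generated by inertia is a quotient of
\[ \Bigl(\bigoplus_{\mathfrak l\mid\ell\in S}\ZZ_p(1)\Bigr)\Big/\ZZ_p(1), \]
where the diagonal copy comes from the global roots of unity. This module has length $0$ at $\eps^{1+i}$ for $i>0$, and length $|S|-1$ at $\eps$. In both cases the sum of the two lengths is the order at $t=0$ of the $i$-th factor of \eqref{b}.
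\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $L(A,1)=0$, and put $\nu=1+\ord_{t=0}b_m$. By Proposition \ref{approx} we have $\Lambda(0)=0$, so Proposition \ref{ideal} gives $y(\mathfrak a)\subset(t^\nu)$. By Proposition \ref{lower},
\[ \sum_{i\ne0}\len\Sel_i\ge1+\ord_{t=0}b_m . \]
By Proposition \ref{upper}, $\Sel_{p^\infty}(A/\QQ)$ is therefore infinite.
\end{proof}

\end{document}
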